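\documentclass[letterpaper, 11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper, left=3cm,right=3cm, top=3cm, bottom=3cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue, urlcolor=red]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\wU}{{\widetilde{U}}}
\newcommand{\wV}{{\widetilde{V}}}
\newcommand{\wY}{{\widetilde{Y}}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fU}{{\mathfrak U}}
\newcommand{\mm}{{\mathsf m}}
\newcommand{\ord}{\operatorname{ord}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
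\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[An irrationality measure for the Catalan constant]{Local systems and an irrationality measure\\ for the Catalan constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Catalan constant $\bG=1-1/3^2+1/5^2-\cdots$ is not a Liouville number: its irrationality exponent is less than $300000$. We first attach a local system of rank 4 to the determinants in OpenAI's proof that $\bG$ is irrational. We then prove a general theorem on approximate solutions of Pad\'e problems for stable local systems. Together with an explicit Wronskian estimate, it shows that enough of these determinants remain small when $\bG$ is replaced by a nearby number.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation and context}
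This paper concerns the quantitative side of Brown's program \cite{Br16} of obtaining irrationality proofs from algebraic geometry. The irrationality exponent $\mu(\alpha)$ of an irrational real number $\alpha$ is the supremum of the $\mu$ for which
\[
|\alpha-a/b| \ < \ b^{-\mu}\qquad (a\in\Z,\ b\in\Z_{>0})
\]
has infinitely many solutions. One calls $\alpha$ a Liouville number if $\mu(\alpha)=\infty$. No period is expected to be a Liouville number. An irrationality proof in the style of Ap\'ery \cite{Apery}, by linear forms in $1$ and $\alpha$ with known exponential rates, bounds $\mu(\alpha)$ at no extra cost.

No such proof is known for the Catalan constant
\[
\bG \ = \ \sum_{k\geq 0}\frac{(-1)^k}{(2k+1)^2} \ = \ L(2,\chi_{-4}).
\]
Linear forms in $1$ and $\bG$ were constructed by Rivoal and Zudilin \cite{RZ} and by Nesterenko \cite{Nesterenko}. Eskandari, Murty and Nemoto \cite{EMN} obtained a large family from a 2-dimensional mixed motive, and asked whether it could lead to irrationality. Eskandari \cite{Eskandari} has since given explicit approximations with error at most $b^{-0.62}$, whereas irrationality requires $o(b^{-1})$.

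The irrationality of $\bG$ was proved in September 2026 by OpenAI \cite{OAI}.\footnote{A different proof was claimed by Sun \cite{Sun} and has been disputed by Wachs \cite{Wachs}.} The proof uses determinants of linear forms, in the spirit of Zudilin \cite{Zudilin}. As is pointed out there, it does not give an irrationality measure. In December 2026 OpenAI \cite{OAI2} announced algebraic independence theorems that include the transcendence of $\bG$ (see \cite[\S 4.3]{Xiang} for the statement). These statements are also qualitative, and we do not use them. Determinants have given irrationality measures for $\zeta(3)$ and $\zeta(5)$ (see \cite{DR}, \cite{Davidson}), but we know of no earlier finite bound for $\mu(\bG)$. Our main result is the following.

\begin{thm}\label{thm: main}
We have $\mu(\bG)<300000$. In particular, there is a constant $c>0$ such that
\[
\left|\bG-\frac ab\right| \ \geq \ \frac{c}{b^{\,300000}}
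\]
for all integers $a$ and $b\geq 1$.
\end{thm}

Consequently, the linear forms of \cite{EMN} are either zero or bounded below in terms of the complexity of the integrand. Let $\Delta$ be the simplex $x,y,1-x-y\geq 0$, and let $\|F\|_1$ be the sum of the absolute values of the coefficients of a polynomial $F$.

\begin{cor}\label{cor: forms}
There is $c>0$ with the following property. Let $F\in\Z[x,y]$ have degree $d$ and satisfy $F(-y,x)=F(x,y)$. If the integral below is not zero, then
\[
\left|\int_\Delta\frac{F\,dxdy}{1-x^2-y^2}\right| \ \geq \ c\,\bigl(10^d\,\|F\|_1\bigr)^{-300000}.
\]
\end{cor}

Theorem \ref{thm: main} falls far short of the expected equality $\mu(\bG)=2$, and our proof does not compute $c$. It also depends on the archimedean estimate and the nonvanishing result of \cite{OAI}, which we quote in \S\ref{sec: setting} and do not reprove.

Let us explain what has to be added to them. The construction of \cite{OAI} gives polynomials $\Phi_N\in\Z[X]$ of degree at most $48N$ with $|\Phi_N(\bG)|<e^{-0.3N^2}$. By the box principle, polynomials this small exist for Liouville numbers too. What we need is that $\Phi_N$ is small on a disc of radius $e^{-O(N)}$ about $\bG$. We must therefore exclude the possibility that $\Phi_N(\bG)$ is small only because a root of $\Phi_N$ is extremely close to $\bG$. The integrals involved change sign, so positivity does not exclude it.

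Our tool is a general result about local systems (Theorem \ref{thm: persistence}). It says that if the Pad\'e problems attached to a stable local system have super-exponentially accurate solutions over arbitrarily long runs of consecutive levels, then they have exact solutions at \emph{every} level. Thus the nonvanishing of one determinant bounds the inverse matrices for a set of $N$ with bounded gaps.

\subsection{Contents of the paper}
Section \ref{sec: setting} recalls the matrices of \cite{OAI} and lists the facts about them that we use. In \S\ref{sec: construction} we construct a stable local system of rank 4 whose sections are the kernels of these matrices. The link between Pad\'e approximation and monodromy goes back to Chudnovsky \cite{Chudnovsky} (see also \cite{MT}), and our notion of stability is that of Simpson \cite{Simpson}. Section \ref{sec: asymptotic} proves the general theorem.

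Sections \ref{sec: I}--\ref{sec: III} return to the linear forms in $1$ and $\bG$. Section \ref{sec: I} bounds the denominators of the determinants. Section \ref{sec: II} bounds the singular values of the matrices from below: the smallest one by the general theorem, and all but a bounded number by an explicit computation. Only the second bound affects the exponent. Section \ref{sec: III} deduces Theorem \ref{thm: main} and Corollary \ref{cor: forms}.

\section{The setting and notation}\label{sec: setting}
The definitions in this section are those of \cite[\S 2]{OAI}, in slightly different notation. Let $f=\sqrt{1-t^2}$ and $w=t/(1+f)$, so that $1/t=(w^{-1}+w)/2$ and $f/t=(w^{-1}-w)/2$. A star denotes the involution $w\mapsto 1/w$. Let $N\geq 1$ and $n=48N$. A \emph{row} is a complex linear combination $R$ of the $n$ functions
\[
R_k=(1-t)^{2N}\,t^{63N-1}\,w^k\qquad(-4N\leq k<44N).
\]
We identify it with its row vector of coordinates. Set
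\[
P=\frac{R+R^*}{2},\qquad D=\frac{t(R^*-R)}{2f}.
\]
For $R=R_k$ these equal $(1-t)^{2N}t^{63N-1}$ times $T_{|k|}(1/t)$ and $\operatorname{sgn}(k)U_{|k|-1}(1/t)$ respectively, where $T$ and $U$ are the Chebyshev polynomials. Thus $P$ and $D$ are polynomials whose coefficients $P_i,D_i$ vanish unless $19N\leq i<65N$. At $t=0$ we have
\begin{equation}\label{eq: contact}
tP/f-D=tR/f=O(t^{59N}),\qquad tP/f+D=tR^*/f=O(t^{19N+1}).
\end{equation}
Let $\varrho_R=|t|P/f-\frac32\,\mathbf 1_{t>0}\,D$ on $(-1,1)$.

We need four sequences of rational numbers. Let $c_l=4^{-l}\binom{2l}{l}$ if $l\in\Z_{\geq0}$, and $c_l=0$ otherwise. Let $z_0=0$ and $z_d=(1+\frac12+\cdots+\frac1{|d|})/|d|$ for $d\neq0$. Let $m_0=2$, $m_i=0$ for $i<0$, and $(i+1)m_i=i\,m_{i-2}$ for $i\geq1$. Finally, let $\kappa_0=\kappa_{-1}=0$, $\kappa_1=2$, and for $d\geq2$,
\begin{equation}\label{eq: kappa}
d\kappa_d=(d-1)\kappa_{d-2}+m_{d-2}+m_{d-1},\qquad (d-1)\kappa_{-d}=(d-2)\kappa_{2-d}+\frac2{d-1}.
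\end{equation}
With $X$ an indeterminate, put
\begin{gather*}
A_v=\sum_iP_i\,m_{i-v-1}-\frac32\sum_{i>v}\frac{D_i}{i-v},\\
K_j=\sum_iP_i\,\bigl(\kappa_{i-j}+4Xc_{(i-j)/2}\bigr)-\frac32\sum_iD_i\,z_{i-j},
\end{gather*}
and
\begin{equation}\label{eq: F}
F_j(R;X)=K_j-\sum_{v=0}^{j-1}\frac{A_v}{j-v}.
\end{equation}
Let $S_N(X)$ be the $n\times n$ matrix such that the entries of the row vector $R\,S_N(X)$ are
\begin{equation}\label{eq: S}
\sum_{v=0}^{4N}(-1)^v\binom{4N}{v}F_{7N+k+v}(R;X)\qquad(0\leq k<n).
\end{equation}
Write $S_N(X)=S_N(\bG)+(X-\bG)B_N$. We use the following facts from \cite{OAI}.
\begin{enumerate}[label=(\arabic*)]
\item (\S 2.) For $0\leq j<59N$,
\[
F_j(R;\bG)=\int_{-1}^1\int_0^1\frac{\varrho_R(t)\,s^j}{1-ts}\,ds\,dt.
\]
\item (\S\S 2--3.) For an odd prime $p$ and $|d|<65N$, the valuations $v_p(m_d)$ and $v_p(\kappa_d)$ are at least $-O(\log (2N)/\log p)$. If $p^2>260N$, then $p\,m_d$ and $p^2\kappa_d$ lie in $\Z_p$.
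\item (\S 2.) There are constants $\epsilon_1,\epsilon_2\in\Q_2$ such that for $0\leq i,j<65N$,
\[
v_2\Bigl(\kappa_{i-j}-\sum_{v=0}^{j-1}\frac{m_{i-v-1}}{j-v}-\epsilon_1c_{(i-j)/2}-\epsilon_2c_{(j-i-1)/2}\Bigr)\ \geq\ i-O(\log 2N).
\]
\item (\S 4.) The polynomial $\det S_N(X)$ is not zero when $N$ is a sufficiently large prime.
\item (\S\S 5--7.) We have
\[
\limsup_{N\to\infty}\ \left(\frac{\log|\det S_N(\bG)|}{(48N)^2}-\frac{\log2}{2}\right)\ \leq\ -2.290939875.
\]
\end{enumerate}
Facts (1)--(3) and (5) are unconditional in op.\ cit. Fact (4) is phrased there as the nonvanishing of the determinant at a hypothetical rational value of $\bG$. It comes from an exact computation modulo the prime $N$, in which the term containing $\bG$ drops out. We need it for one value of $N$ only.

Unless indicated otherwise, norms of vectors are Euclidean. We write $W(g_1,\ldots,g_k)$ for the Wronskian, and $\mm(F)$ for the logarithmic Mahler measure of a polynomial $F$ in one variable.

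\section{Construction of the local system $V$}\label{sec: construction}
\subsection{Weighted local systems}
Let $\Sigma\subset\PP^1(\Q)$ be a finite set containing $0$ and $\infty$. Let $U=\PP^1\setminus\Sigma$, with coordinate $u$, and let $\wU$ be the universal cover of $U(\C)$, with group $\Gamma$. For $x\in\Sigma$ let $t_x=u-x$ (or $1/u$ if $x=\infty$), and write $z=t_x^{1/2}$. Choose a small punctured disc about $x$ and a component of its preimage in $\wU$. Let $T_x\in\Gamma$ be the local monodromy on this component. For a holomorphic function $g$ on $\wU$ and $a\in\frac12\Z$, we write $\ord_xg\geq a$ if on this component
\begin{equation}\label{eq: order}
g=z^{2a}\sum_l h_l(z)\,(\log z)^l,
\end{equation}
where the sum is finite and the $h_l$ are holomorphic on the full disc.

\begin{defn}
A \emph{weighted local system} consists of:
\begin{enumerate}[label=$(\alph*)$]
\item a finite-dimensional complex representation $V$ of $\Gamma$ on which every $T_x^2$ is unipotent;
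\item for each $x\in\Sigma$, a decreasing exhaustive filtration of $V$ by $T_x$-stable subspaces $V_x^\omega$, indexed by a finite set of integers $\omega$, called the weights;
\item numbers $c_{x,\omega}\in\frac12\Z$ such that $N\omega+c_{x,\omega}$ increases with $\omega$ for every $N\geq1$.
\end{enumerate}
A \emph{section of level $N$} is a $\Gamma$-equivariant linear map $y$ from $V$ to the holomorphic functions on $\wU$ such that
\[
\ord_x y(v)\ \geq\ N\omega+c_{x,\omega}\qquad\text{for all $x$, all $\omega$ and all }v\in V_x^\omega.
\]
For a subspace $V'\subset V$ with the induced filtrations, put $\deg_xV'=\sum_\omega\omega\dim\operatorname{Gr}^\omega_xV'$ and $\deg V'=\sum_x\deg_xV'$. We call $V$ \emph{stable} if $\deg V=0$ and $\deg V'<0$ for every nonzero proper $\Gamma$-stable subspace $V'$.
\end{defn}

\subsection{The local system of the Catalan constant}\label{sec: catalan system}
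Take $\Sigma=\{0,1,-1,\infty\}$ and $\varpi(u)=(u-1)^{4N}u^{-59N}$. To a row $R$ we attach four functions on $\C\setminus\R$:
\[
y_1=\frac{uP(u)}{f(u)},\qquad y_2=D(u),\qquad y_3=\int_{-1}^1\frac{\varrho_R(t)\,dt}{u-t},\qquad y_4=\frac1{\varpi(u)}\int_1^\infty\frac{\varpi(t)\,y_3(t)\,dt}{u-t}.
\]
Their boundary values from above and below agree on $\R\setminus\Sigma$, except that
\begin{alignat*}{4}
y_1^+&=-y_1^-&\quad&\text{for }|u|>1,\qquad\quad& y_3^+-y_3^-&=2\pi i\,y_1&\quad&\text{on }(-1,0),\\
y_4^+-y_4^-&=-2\pi i\,y_3&&\text{on }(1,\infty),& y_3^+-y_3^-&=-2\pi i\,(y_1-\tfrac32y_2)&&\text{on }(0,1).
\end{alignat*}
These relations do not depend on $N$ or $R$. They define a representation $V=\langle e_1,\ldots,e_4\rangle$ of $\Gamma$, triangular with diagonal entries $\pm1$, for which the map $y_R:e_i\mapsto y_i$ is equivariant. All branches are taken from the upper half-plane. We define the filtrations by the following table.
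\[
\begin{array}{c|c|r|r}
x&V_x^\omega&\omega&c_{x,\omega}\\ \hline
0&\langle e_1-e_2,\,e_4\rangle&59&0\\
&\langle e_1,e_2,e_4\rangle&19&1\\
&V&0&0\\ \hline
-1&V&0&-1/2
\end{array}
\qquad\qquad
\begin{array}{c|c|r|r}
x&V_x^\omega&\omega&c_{x,\omega}\\ \hline
1&\langle e_1,e_2\rangle&2&-1/2\\
&\langle e_1,e_2,e_3\rangle&0&0\\
&V&-4&0\\ \hline
\infty&\langle e_3\rangle&0&1\\
&\langle e_3,e_4\rangle&-7&1\\
&V&-65&1
\end{array}
\]

\begin{lem}\label{lem: stable}
These data form a stable weighted local system.
\end{lem}
\begin{proof}
The operator $T_0$ fixes $e_1,e_2,e_4$, the operator $T_\infty$ fixes $e_1,e_2,e_3$, and
\begin{equation}\label{eq: monodromy}
(T_0-1)e_3=2\pi i\,(2e_1-\tfrac32e_2),\qquad (T_\infty-1)e_4=\pm2\pi i\,e_3.
\end{equation}
So each filtration is stable under the local monodromy. Moreover, $T_{-1}e_1=-e_1$ and $T_{-1}e_2=e_2$. It follows that the only nonzero proper $\Gamma$-stable subspaces are $\langle e_1\rangle$, $\langle e_2\rangle$, $\langle e_1,e_2\rangle$ and $\langle e_1,e_2,e_3\rangle$. Their degrees are $-44$, $-44$, $-48$ and $-48$. Finally, $\deg V=137+0+0-137=0$.
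\end{proof}

Substituting $s=1/t$ in fact (1) gives $F_j(R;\bG)=\int_1^\infty t^{-j-1}y_3(t)\,dt$. Hence the entries of $R\,S_N(\bG)$ are, in reverse order, the moments
\[
\mu_l=\int_1^\infty t^l\,\varpi(t)\,y_3(t)\,dt\qquad(0\leq l<n).
\]
Expanding $1/(u-t)$ to order $n$ in the definition of $y_4$, we get
\begin{equation}\label{eq: flat}
\ord_\infty(y_4-y_4^\flat)\geq-7N+1,\qquad\text{where}\qquad y_4^\flat=\frac1{\varpi(u)}\sum_{l<n}\mu_l\,u^{-l-1}.
\end{equation}

\begin{prop}\label{prop: kernel}
For every row $R$, the map $y_R$ satisfies all the conditions for a section of level $N$, except possibly the bound $\ord_\infty y_4\geq-7N+1$. The sections of level $N$ are exactly the $y_R$ with $R\,S_N(\bG)=0$.
\end{prop}
\begin{proof}
The first assertion follows from \eqref{eq: contact} and the usual bounds for Cauchy integrals near their endpoints. By \eqref{eq: flat}, $y_R$ is a section if and only if all the $\mu_l$ vanish.

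Now let $y$ be any section of level $N$. The functions $P=fy(e_1)/u$ and $D=y(e_2)$ are single-valued. By the order conditions they are polynomials of degree less than $65N$, divisible by $(1-u)^{2N}$. Therefore $R=P-fD/t$ is $(1-t)^{2N}t^{63N-1}$ times a Laurent polynomial in $w$. The conditions at $0$ say that \eqref{eq: contact} holds, and this confines the exponents of $w$ to $[-4N,44N)$. So $R$ is a row.

The map $y-y_R$ vanishes on $e_1$ and $e_2$. Its value at $e_3$ is thus single-valued. It has no finite poles and vanishes at $\infty$, so it is zero. Its value at $e_4$ is then single-valued as well. The product of this value with $\varpi$ has no finite poles and vanishes at $\infty$. Hence $y=y_R$.
\end{proof}

\section{Asymptotic sections}\label{sec: asymptotic}
In this section $V$ is an arbitrary stable weighted local system, of dimension $r$.

\subsection{The statement}
Fix a sequence of integers $N=(N_i)$ tending to infinity, and a non-principal ultrafilter $\fU$ on the indices. Assertions about sequences are understood to hold for $\fU$-almost all $i$. A sequence of complex numbers is \emph{moderate} if it is bounded by $e^{AN_i}$ for some $A$, and \emph{negligible} if it is bounded by $e^{-AN_i}$ for every $A$. The moderate sequences form a valuation ring $\cO$ in the ultrapower of $\C$, and the negligible ones form its maximal ideal (compare \cite{LR}). The residue field $\F$ is algebraically closed and contains $\C$. The class $\nu\in\F$ of $N$ is transcendental over $\Q$.

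A sequence of holomorphic functions is moderate (resp.\ negligible) if its supremum on each compact set is so. Let $\cR$ be the differential $\F$-algebra of moderate sequences on $\wU$ modulo negligible ones. For $g\in\cR$ and a sequence $a=O(N)$ in $\frac12\Z$, we write $\ord_xg\geq a$ if \eqref{eq: order} holds up to a negligible error, with a fixed number of terms and with moderate $h_l$. For $j\in\Z$, an \emph{asymptotic section of level $N+j$} is an equivariant linear map $y:V\to\cR$ such that $\ord_xy(v)\geq(N+j)\omega+c_{x,\omega}$ for all $v\in V_x^\omega$.

\begin{thm}\label{thm: persistence}
Suppose that $V$ has a nonzero asymptotic section of level $N+j$ for every $j\in\Z$. Then $V$ has a nonzero section of level $N_0$ for every integer $N_0\geq1$.
\end{thm}

The asymptotic sections define a connection over $\F$ that satisfies infinitely many closed conditions, one for each $j$. These amount to finitely many equations. We can therefore lift it to complex connections, very close to $V$, that satisfy all the conditions exactly. This includes the condition for $j=N_0-N_i$, and we conclude by passing to the limit.

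\subsection{The ring $\cR$}
\begin{lem}\label{lem: R} \
\begin{enumerate}[label=$(\alph*)$]
\item The ring $\cR$ is an integral domain. Elements of $\cR$ with zero Wronskian are linearly dependent over $\F$.
\item Let $g\in\cR$ be $\Gamma$-invariant, with $\ord_xg\geq a_x$ for all $x\in\Sigma$. If the $a_x$ are bounded, then $g$ lies in $\F[U]$ and has order at least $a_x$ at $x$ in the usual sense. If $\sum_xa_x>0$, then $g=0$, whether or not the $a_x$ are bounded.
\end{enumerate}
\end{lem}
\begin{proof}
By the three circles theorem, a moderate sequence that is negligible on one disc is negligible everywhere.

$(a)$ Let $g\neq0$. By the minimum modulus theorem \cite[Ch.\ I, Theorem 11]{Levin}, there are circles, depending on $i$ but enclosing a fixed disc and contained in a fixed compact set, on which $1/g$ is moderate. If $gh=0$, then $h$ is negligible on these circles, hence on the disc, and so $h=0$. If $h'g-hg'=0$, then $(h/g)'$ is negligible on the circles, and the same argument gives $h\in\F g$. So the fraction field of $\cR$ has field of constants $\F$, and the Wronskian criterion applies.

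$(b)$ Invariance under $T_x$ lets us discard the logarithms and the odd powers of $z$ in \eqref{eq: order}. Remove small discs about $\Sigma$, cut the rest of the sphere along arcs to get a simply connected polygon, and apply Cauchy's formula to $g$ on this polygon. The two sides of each arc cancel up to a negligible error. If the $a_x$ are bounded, the circles contribute principal parts of bounded degree and a constant. This proves the first assertion. The second follows after multiplying $g$ by the unit $\prod_{x\neq\infty}(u-x)^{-\lceil a_x\rceil}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: persistence}}
The argument has five steps.

\smallskip
\underline{Step one}: \emph{a nonzero asymptotic section $y$ is injective on $V\otimes\F$.} This is Shidlovsky's lemma in the form of a Fuchs relation (compare \cite{BB}). Let $V'$ be the kernel, and suppose $V'\neq0$. The stable subspaces of degree $\geq0$ form closed subvarieties of Grassmannians defined over $\C$. Hence stability persists over $\F$, and $\deg V'\leq-1$. Let $W$ be the Wronskian of the image of a basis of $(V\otimes\F)/V'$. By Lemma \ref{lem: R}$(a)$, $W\neq0$. Choosing the basis to be adapted to the quotient filtration at $x$ gives
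\[
\ord_xW\ \geq\ N(\deg_xV-\deg_xV')-O(1).
\]
These bounds have positive sum, and $W^2$ is $\Gamma$-invariant. This contradicts Lemma \ref{lem: R}$(b)$.

\smallskip
\underline{Step two}: \emph{a connection over $\F$.} Let $M$ be the set of equivariant maps $y:V\to\cR$ such that $\ord_xy(v)\geq N\omega-O(1)$ for all $v\in V^\omega_x$, where the constant may depend on $y$. It is an $\F[U]$-module stable under $d/du$. Put
\[
\delta=\prod_{x\neq\infty}(u-x)^{N\deg_xV+\eta_x},\qquad\text{where }\eta_x\in\{0,\tfrac12\}\text{ and }\det T_x=e^{2\pi i\eta_x}.
\]
Since $\deg V=0$, Lemma \ref{lem: R}$(b)$ shows that the determinant of any $r$ elements of $M$ lies in $\delta\,\F[U]$. By step one, the determinant of $y,y',\ldots,y^{(r-1)}$ is nonzero for a nonzero asymptotic section $y$. Cramer's rule now embeds $M$ in $\F[U]^r$. So $M$ is free of rank $r$.

Let $M_{x,j}$ be the set of elements of $M$ that satisfy the conditions of level $N+j$ at $x$. Every element of $M$ is carried into $M_{x,j}$ by a power of $t_x$, and the Cramer coordinates of the elements of $M_{x,j}$ have poles of bounded order at $x$. So $M_{x,j}$ spans a lattice over the local ring of $\PP^1_\F$ at $x$. These lattices extend $M$ to a vector bundle $E_j$ on $\PP^1_\F$, and by hypothesis $H^0(E_j)\neq0$.

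The set $M_{x,j}$ is stable under $\theta=t_x\,d/dt_x$, so the connection is logarithmic on $E_j$. Let
\[
\mathcal A_{x,j}=\bigl\{(\nu+j)\omega+c_{x,\omega}+\eta\ :\ \omega\text{ a weight at }x,\ \eta\in\{0,\tfrac12\}\bigr\}.
\]
For $y\in M_{x,j}$ and $v\in V_x^\omega$, a power of $\prod_{\alpha\in\mathcal A_{x,j}}(\theta-\alpha)$ kills the two lowest powers of $z$ in the expansion \eqref{eq: order} of $y(v)$. It therefore maps $y$ into $t_xM_{x,j}$. Thus the eigenvalues of the residue of $E_j$ at $x$ lie in $\mathcal A_{x,j}$. Since $\nu$ is transcendental, the elements of $\mathcal A_{x,j}$ are distinct modulo $\Z$. So $E_j$ is the unique logarithmic extension of $M$ with eigenvalues in these sets \cite[II.5]{Deligne}.

\smallskip
\underline{Step three}: \emph{lifting.} Split $E_0$ as a sum of line bundles. The logarithmic connections on this split bundle whose residues have the same characteristic polynomials as ours form an affine scheme $\mathcal S$ of finite type over $\Q(\nu)$. The generalized eigenspaces of the residues are vector bundles on $\mathcal S$. An elementary modification along one of them shifts its eigenvalue by $\pm1$. Finitely many such modifications produce a bundle $\mathcal E_j$ on $\PP^1\times\mathcal S$ with residue eigenvalues in $\mathcal A_{x,j}$. By semicontinuity,
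\[
Z=\bigcap_{j\in\Z}\ \{s\in\mathcal S: H^0(\mathcal E_{j,s})\neq0\}
\]
is a closed subvariety of $\mathcal S$. By step two, our connection is a point of $Z(\F)$.

Choose transcendental real numbers $0<\varepsilon_i<e^{-N_i^2}$, and let $\tilde\nu=(N_i+\varepsilon_i)$. Then $\Q(\tilde\nu)$ is a subfield of $\cO$. The ring $\cO$ is henselian of residue characteristic $0$, so the map $\cO\to\F$ has a ring-theoretic section taking $\nu$ to $\tilde\nu$. Applying it gives a point of $Z(\cO)$. As $Z$ is defined by finitely many equations, we obtain for almost all $i$ a complex point $s_i$ of $Z$, with $\nu$ specialized to $N_i+\varepsilon_i$. For each such $i$,
\begin{equation}\label{eq: all j}
H^0(\mathcal E_{j,s_i})\neq0\qquad\text{for \emph{every} }j\in\Z.
\end{equation}

\smallskip
\underline{Step four}: \emph{the lifted connections are close to $V$.} The splitting of $E_0$ gives a basis of $M$. Let $Y$ be the matrix over $\cR$ with these elements as columns, and write $Y'=Y\Omega$. We have $(\det Y)'=\operatorname{tr}\Omega\cdot\det Y$. So $\det Y$ is a nonzero constant times a product of powers of the $u-x$ with exponents $O(N)$. Hence $Y^{-1}$ is moderate.

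Let $\widetilde\Omega$ be the connection matrix of $s_i$. Choose a representative of $Y$, and let $\wY$ be the exact solution of $\wY'=\wY\widetilde\Omega$ that agrees with it at a base point. Then
\[
(\wY Y^{-1})'=(\wY Y^{-1})\,(Y\widetilde\Omega-Y')\,Y^{-1},
\]
and the coefficient on the right is negligible. So $\wY-Y$ is negligible. In particular, $\wY$ defines representations $\rho_i$ of $\Gamma$ on the space $V$ that differ negligibly from the given one.

The eigenvalues of $\rho_i(T_x)$ have the form $\pm e^{2\pi\sqrt{-1}\,\varepsilon_i\omega}$. Let $\wV_x^\omega$ be the sum of the generalized eigenspaces belonging to the weights $\geq\omega$. Let $\Theta_x=\log\rho_i(T_x^2)/(2\pi\sqrt{-1})$, with the principal logarithm. It differs negligibly from a nilpotent matrix. By means of $\wY$, we view a local section of $\mathcal E_{j,s_i}$ at $x$ as a map $y$ from $V$ to functions. By the local theory of regular singular points, if $N_i+j\geq1$ then
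\begin{equation}\label{eq: untwist}
z^{-2((N_i+j)\omega+c_{x,\omega})}\ y\bigl(z^{-\Theta_x}v\bigr)\quad\text{is holomorphic in $z$ for every }v\in\wV_x^\omega.
\end{equation}

Let $\overline V{}_x^\omega\subset V\otimes\F$ be the reduction of $\wV_x^\omega$, spanned by the classes of an orthonormal basis. Up to bounded powers of $t_x$, the columns of $\wY$ satisfy \eqref{eq: untwist} with $j=0$. So every column $y$ of $Y$ has $\ord_xy(v)\geq N\omega-O(1)$ for $v\in\overline V{}^\omega_x$. Suppose that such a $v$ is not in $V_x^\omega\otimes\F$. Including it in a basis adapted to $V_x^\bullet$ gives $\ord_x\det Y\geq N(\deg_xV+1)-O(1)$. Then Lemma \ref{lem: R}$(b)$ gives $\det Y=0$, which is false. Hence $\overline V{}_x^\omega\subset V_x^\omega\otimes\F$.

The traces of the residues of $E_0$ sum to an integer. Taking the coefficient of $\nu$ shows that the filtrations $\wV_x^\bullet$ have total degree $0=\deg V$. So all these inclusions are equalities. In particular, $\wV_x^\omega$ tends to $V_x^\omega$ along $\fU$.

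\smallskip
\underline{Step five}: \emph{passing to the limit.} Apply \eqref{eq: all j} with $j=N_0-N_i$. We obtain nonzero $\rho_i$-equivariant maps $y_i$ satisfying \eqref{eq: untwist} with $N_i+j=N_0$. Fix a compact subset of $\wU$ that covers the complement of very small discs about $\Sigma$. Scale $y_i$ to have norm $1$ on it. By equivariance, the $y_i$ are bounded on each translate of this set. By the maximum principle, the functions \eqref{eq: untwist} are bounded on the discs, uniformly for unit vectors $v$. So the $y_i$ form a normal family on $\wU$. Their limit along $\fU$ is nonzero, and it is equivariant for the given representation. It satisfies the limit of \eqref{eq: untwist}, which says that it is a section of $V$ of level $N_0$. \qed

\section{Linear forms in 1 and $\bG$ -- I: Denominators}\label{sec: I}
\subsection{Overview}
The following estimate and the ideas in its proof are due to \cite[\S\S 2--3]{OAI}. It is formulated there under the hypothesis that $\bG$ is rational. We need it for an indeterminate, so we give a proof.

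\begin{prop}\label{prop: denominators}
There are positive integers $d_N$ such that $\Phi_N(X)=d_N\det S_N(X)$ lies in $\Z[X]$ and
\[
\log d_N\ \leq\ \Bigl(\frac{8609}{2}+\frac{505}{2}\log2+o(1)\Bigr)N^2.
\]
\end{prop}

Since $8609/2+(505/2+1152)\log2-2304\cdot2.290939875=-0.30025\ldots$, fact (5) then gives
\begin{equation}\label{eq: small}
|\Phi_N(\bG)|\ \leq\ e^{-0.3002\,N^2}\qquad\text{for all large }N.
\end{equation}

We regard $F_j$, $K_j$, $A_v$, $P_i$ and $D_i$ as column vectors indexed by the rows $R_k$. By \eqref{eq: S}, the columns of $S_N(X)$ are integer combinations of the $52N$ vectors $F_j$ with $7N\leq j<59N$. We extend $v_p$ to $\Q_p(X)$ by the Gauss norm, and write $\mathfrak o$ for the valuation ring.

\subsection{The prime 2}
Write $P=(1-t)^{2N}\sum_a\mathbf p_at^{63N-1-a}$ and $D=(1-t)^{2N}\sum_a\mathbf d_at^{63N-1-a}$. The vectors $\mathbf p_a$ and $\mathbf d_a$ consist of coefficients of Chebyshev polynomials, so they have valuation at least $a-1$. By \eqref{eq: contact}, $\sum_iP_ic_{(j-i-1)/2}=D_j$ for $j<59N$. Also $v_2(c_l)\geq-2l$. Thus fact (3) splits $F_j$ into three vectors, whose valuations are as follows up to errors $O(\log 2N)$:
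\begin{enumerate}[label=(\roman*)]
\item a vector of valuation at least $63N$;
\item the vector $(4X+\epsilon_1)\sum_iP_ic_{(i-j)/2}$, a combination of the $\mathbf p_a$ with coefficients of valuation at least $a+j-65N$;
\item a combination of the $\mathbf d_a$ with coefficients of valuation at least $0$.
\end{enumerate}
Expand the determinant of $n$ of the $F_j$ multilinearly. Consider a nonzero term with $k$ columns of type (ii) and $l$ of type (iii). Its indices $a$ are distinct within each type, and its indices $j$ are distinct and at least $7N$. Up to $O(N\log 2N)$, its valuation is therefore at least
\[
\tfrac32k^2-58Nk+\tfrac12l^2+63N(48N-k-l).
\]
This is smallest when $l=48N-k$, and then it equals $2k^2-106Nk+1152N^2\geq-\frac{505}2N^2$.

\subsection{The odd primes}
By fact (2), the odd primes with $p^2\leq260N$ contribute $o(N^2)$ to $\log d_N$. Suppose $p^2>260N$. Then $pA_v$, $p^2K_j$ and $p^2F_j$ are integral.

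\begin{lem}\label{lem: odd} \
\begin{enumerate}[label=$(\alph*)$]
\item $A_v$ is integral for $v\geq65N-p$, and $K_j$ is integral for $65N-p\leq j<19N+p$.
\item $pK_j\equiv A_j\pmod{\mathfrak o^n}$ for $65N-2p\leq j<19N+p$.
\end{enumerate}
\end{lem}
\begin{proof}
The definitions show that $m_{d-1}$, $\kappa_d$ and $z_d$ are integral for $|d|<p$, and so are all the $c_l$. This gives $(a)$. For $(b)$ we need $pz_d-1/d$ and $e_d=p\kappa_d-m_{d-1}$ to be integral for $p\leq d<\min(2p,65N)$. The first is clear. By \eqref{eq: kappa}, we have $e_p=(p-1)\kappa_{p-2}+m_{p-2}$ and $de_d=(d-1)e_{d-2}+p(m_{d-2}+m_{d-1})$. The second follows by induction.
\end{proof}

Let $\Lambda$ be the module generated by $\mathfrak o^n$ and our $52N$ vectors $F_j$. Let $\ell_p$ be the length of $\Lambda/\mathfrak o^n$. Then $v_p(\det S_N)\geq-\ell_p$, and $\ell_p\leq2n=96N$. Put $s=p/N$, and write $a_+=\max(a,0)$.

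Suppose first that $25\leq s\leq34.5$. Then $\ell_p$ is at most $n$ plus the dimension of the span of the $pF_j$ modulo $\mathfrak o^n$. By \eqref{eq: F} and Lemma \ref{lem: odd}, we have $pF_j\equiv0$ for $65N-p\leq j<p$, and
\[
pF_j\equiv A_j\equiv-pF_{j+p}\qquad\text{for }\max(7N,\,65N-2p)\leq j<19N.
\]
Hence $\ell_p/N\leq48+52-\min(12,2s-46)-(2s-65)_+$.

Suppose next that $s>34.5$. The $A_v$ generate a module of length at most $(65N-p)_+$ modulo $\mathfrak o^n$. Work modulo this module as well. For $j<p$ we have $F_j\equiv K_j$, which is killed by $p$ and is zero if $j\geq65N-p$. For $p\leq j<19N+p$ we have $F_j\equiv-A_{j-p}/p$, which is killed by $p$. The other $F_j$ are killed by $p^2$. Hence
\[
\ell_p/N\ \leq\ (65-s)_++(58-s)_++\min\bigl(19,(59-s)_+\bigr)+2(40-s)_+.
\]
Altogether $\ell_p\leq N\lambda(p/N)$, where $\lambda$ vanishes beyond $65$ and is otherwise given by
\[
\begin{array}{c|c|c}
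s&\lambda(s)&\text{integral}\\ \hline
[0,25]&96&2400\\
{[25,29]}&146-2s&368\\
{[29,32.5]}&88&308\\
{[32.5,34.5]}&153-2s&172
\end{array}
\qquad\qquad
\begin{array}{c|c|c}
s&\lambda(s)&\text{integral}\\ \hline
[34.5,40]&222-4s&401.5\\
{[40,58]}&182-3s&630\\
{[58,59]}&124-2s&7\\
{[59,65]}&65-s&18
\end{array}
\]
The integrals sum to $8609/2$. The prime number theorem completes the proof of Proposition \ref{prop: denominators}. \qed

\section{Linear forms in 1 and $\bG$ -- II: Singular values}\label{sec: II}
\subsection{The smallest singular value}
\begin{prop}\label{prop: inverse}
Suppose that $\det S_{N_0}(\bG)\neq0$ for some $N_0\geq1$. Then there is $k$ such that for every large $N$, some $N'$ with $|N'-N|\leq k$ has $S_{N'}(\bG)$ invertible and $\|S_{N'}(\bG)^{-1}\|\leq e^{kN}$.
\end{prop}
\begin{proof}
Suppose not. Then for each $i$ there is $N_i>2i$ such that, for all $|j|\leq i$, some row $R^{i,j}$ of norm $1$ satisfies $\|R^{i,j}S_{N_i+j}(\bG)\|\leq e^{-iN_i}$. Fix $j$, and consider the maps $y_{R^{i,j}}$ of \S\ref{sec: catalan system}. They form a moderate sequence, as one sees by deforming the contours of the Cauchy integrals. The sequence is not negligible, by Parseval's identity for the Laurent polynomial in $y_1-y_2=uR/f$ on the circle $|w|=1/3$. The functions $y_4^\flat$ in \eqref{eq: flat} are negligible. So Proposition \ref{prop: kernel} shows that we have a nonzero asymptotic section of level $N+j$. (The coefficients in \eqref{eq: order} are moderate by the maximum principle.)

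By Lemma \ref{lem: stable} and Theorem \ref{thm: persistence}, there is a nonzero section of level $N_0$. By Proposition \ref{prop: kernel}, $S_{N_0}(\bG)$ is singular, a contradiction.
\end{proof}

\subsection{A lemma on Mahler measures}
\begin{lem}\label{lem: mahler}
Let $F$ and $H$ be nonzero polynomials of degrees at most $d$ and $d'$. Suppose that $\max_{|u|=r}|F/H|\geq C r^e$ for almost all $r\in(0,1)$, where $C>0$. Then
\[
\mm(F)\ \geq\ \mm(H)+\log C-(e+d')\log4-0.38\,d.
\]
\end{lem}
\begin{proof}
Write $H=h\prod(u-\alpha)$. On $|u|=r$ we have $|F|\leq(1+r)^de^{\mm(F)}$ and $|H|\geq|h|\prod\bigl|r-|\alpha|\bigr|$. Take logarithms and average over $r$ with respect to the measure $dr/(\pi\sqrt{r(1-r)})$. For $a\geq0$, the mean of $\log|r-a|$ is at least $\log^+a-\log4$, with equality at $a=0$. The mean of $\log(1+r)$ is $2\log\frac{1+\sqrt2}2<0.38$.
\end{proof}

\subsection{The other singular values}
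\begin{prop}\label{prop: gap}
There is an absolute constant $c_0$ such that for large $N$, every row $R$ in the span of the $R_k$ with $k\geq-4N+c_0$ satisfies
\[
\|R\,B_N\|\ \leq\ e^{1830N}\,\|R\,S_N(\bG)\|.
\]
\end{prop}
\begin{proof}
By continuity we may assume that $P\neq0$ and $D\neq0$. Then $y_1,\ldots,y_4$ are linearly independent, since every nonzero $\Gamma$-stable subspace of $V$ contains $e_1$ or $e_2$. Let $W_k=W(y_1,\ldots,y_k)$. As the monodromy is triangular, each $fW_k$ is a rational function with poles only in $\Sigma$.

We bound its orders by Proposition \ref{prop: kernel}. At $\pm1$ they are at least $-O(1)$. At $0$, the functions $W_2$ and $W_3$ have order at least $78N-O(1)$. The restriction on $R$ raises the order of $y_1-y_2$ by $c_0$, so
\begin{equation}\label{eq: extra}
\ord_0W_4\ \geq\ 137N+c_0-O(1),
\end{equation}
where the implied constant does not depend on $c_0$. At $\infty$, the functions $W_2$ and $W_3$ are $O(|u|^{130N+O(1)})$. Since $y_4=O(|u|^{55N})$, the function $W_4$ is $O(|u|^{185N+O(1)})$. Up to bounded powers of $u$ and $f$, we can therefore write
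\[
y_1=u^{19N}p_1,\quad y_2=u^{19N}p_2,\quad W_2=u^{78N}w_2,\quad W_3=u^{78N}w_3,\quad W_4=u^{137N}w_4.
\]
Here $p_1,p_2,w_2,w_3,w_4$ are polynomials of degrees at most $46N$, $46N$, $52N$, $52N$, $48N$, up to $O(1)$. The omitted powers change the estimates below by $O(1)$. Let $\mm_+$ and $\mm_-$ be the larger and the smaller of $\mm(p_1)$ and $\mm(p_2)$.

\smallskip
\underline{Step one}: \emph{a lower bound for $\mm(w_4)$.} We integrate the identities
\[
\Bigl(\log\frac{y_2}{y_1}\Bigr)'=\frac{W_2}{y_1y_2},\qquad
\Bigl(\frac{W(y_i,y_3)}{W_2}\Bigr)'=\pm\frac{y_iW_3}{W_2^2}\ \ (i=1,2),\qquad
\Bigl(\frac{W(y_1,y_2,y_4)}{W_3}\Bigr)'=\frac{W_2W_4}{W_3^2}
\]
over the circles $|u+1|=r$, $|u|=r$ and $|u|=1/r$ respectively, where $0<r<1$. The first integral is an odd multiple of $\pi i$, because $y_1$ changes sign. By \eqref{eq: monodromy}, the second has absolute value $3\pi$ or $4\pi$, and the third has absolute value $2\pi$. In each case this bounds from below the maximum of the integrand on the circle, and we apply Lemma \ref{lem: mahler}.

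In the first case the integrand is $u^{40N}w_2/(p_1p_2)$. We use the variable $u+1$ and $(d,d',e)=(92N,92N,0)$. A translation by $1$ changes the logarithmic Mahler measure by at most $\log2$ times the degree, which costs a further $184N\log2$. In the second case we choose $i$ with $\mm(p_i)=\mm_-$, and take $(d,d',e)=(98N,104N,59N)$. In the third case we use the variable $1/u$ and $(d,d',e)=(100N,104N,55N)$. For large $N$ we obtain
\begin{align*}
\mm(w_2)&\geq\mm_++\mm_--291N,\\
\mm(w_3)+\mm_-&\geq2\,\mm(w_2)-264N,\\
\mm(w_4)+\mm(w_2)&\geq2\,\mm(w_3)-259N.
\end{align*}
Adding these with coefficients $3$, $2$, $1$ gives
\begin{equation}\label{eq: lower}
\mm(w_4)\ \geq\ 3\mm_++\mm_--1660N.
\end{equation}

\smallskip
\underline{Step two}: \emph{an upper bound for $\mm(w_4)$.} Let $W^\flat=W(y_1,y_2,y_3,y_4^\flat)$, which is single-valued on $|u|>1$. By \eqref{eq: flat}, $W_4-W^\flat=O(|u|^{137N+O(1)})$ at $\infty$. Fix an odd $c_1$ such that $f^{c_1}W_4$ is a polynomial. By \eqref{eq: extra}, if $c_0$ is large enough, every nonzero coefficient of this polynomial is a Laurent coefficient of $f^{c_1}W^\flat$ of index at least $137N$.

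On $|u|=2$, the functions $y_1,y_2,y_3,y_4^\flat$ and their first three derivatives are bounded, up to a factor $N^{O(1)}$, by
\[
2^{65N}\|P\|_1,\qquad2^{65N}\|D\|_1,\qquad\|P\|_1+\|D\|_1,\qquad2^{59N}\|R\,S_N(\bG)\|
\]
respectively. Moreover, $\|P\|_1\leq2^{46N}e^{\mm(p_1)}$ and $\|D\|_1\leq2^{46N}e^{\mm(p_2)}$. We have $65+65+59+3\cdot46-137=190$ and $190\log2<132$. Cauchy's inequality therefore gives
\begin{equation}\label{eq: upper}
\mm(w_4)\ \leq\ 2\mm_++\mm_-+\log\|R\,S_N(\bG)\|+132N.
\end{equation}

By \eqref{eq: lower} and \eqref{eq: upper}, $\log\|R\,S_N(\bG)\|\geq\mm_+-1792N$. On the other hand, the coefficient of $X$ in $F_j(R;X)$ is at most $4\|P\|_1$ in absolute value. So \eqref{eq: S} gives $\log\|R\,B_N\|\leq\mm_++50N\log2+o(N)\leq\mm_++35N$. The proposition follows.
\end{proof}

\section{Linear forms in 1 and $\bG$ -- III: The irrationality measure}\label{sec: III}
\subsection{Proof of Theorem \ref{thm: main}}
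By \cite{OAI}, $\bG$ is irrational. If it were algebraic, Roth's theorem would give $\mu(\bG)=2$. So we may assume that it is transcendental. By fact (4), the hypothesis of Proposition \ref{prop: inverse} then holds.

Let $a/b$ be a rational number with $b$ large. By Proposition \ref{prop: inverse}, there is an $N$ with
\[
160\log b\ \leq\ N\ \leq\ 160\log b+O(1)
\]
such that $S=S_N(\bG)$ satisfies $\|S^{-1}\|\leq e^{O(N)}$. All the singular values $\sigma_1\geq\cdots\geq\sigma_n$ of $S^{-1}B_N$ are then at most $e^{O(N)}$. By Proposition \ref{prop: gap}, $\sigma_i\leq e^{1830N}$ for $i>c_0$. Put $\rho=e^{-1830N}$. For $|X-\bG|\leq\rho$ we get
\begin{equation}\label{eq: disc}
\left|\frac{\Phi_N(X)}{\Phi_N(\bG)}\right|=\bigl|\det\bigl(1+(X-\bG)S^{-1}B_N\bigr)\bigr|\ \leq\ \prod_{i=1}^n(1+\rho\sigma_i)\ \leq\ e^{O(N)}.
\end{equation}
By Jensen's formula, $\Phi_N$ has $O(1)$ zeros in the disc $|X-\bG|\leq e^{-N}\rho$, counted with multiplicity.

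Suppose that $a/b$ lies in this smaller disc, and let $l=O(1)$ be the order of vanishing of $\Phi_N$ at $a/b$. By Proposition \ref{prop: denominators}, $\Phi_N^{(l)}(a/b)/l!$ is a nonzero element of $b^{-48N}\Z$. Cauchy's inequality, \eqref{eq: disc} and \eqref{eq: small} now give
\[
e^{-0.3N^2}\ \leq\ b^{-48N}\ \leq\ \frac{|\Phi_N^{(l)}(a/b)|}{l!}\ \leq\ (2/\rho)^l\,e^{O(N)}\,|\Phi_N(\bG)|\ \leq\ e^{-0.3002N^2+O(N)}.
\]
This is impossible for large $b$. Hence $|\bG-a/b|>e^{-1831N}$, and $\mu(\bG)\leq160\cdot1831=292960$. \qed

\subsection{Proof of Corollary \ref{cor: forms}}
By \cite[\S 8]{EMN}, the integral equals $a_F+b_F\bG$, where $a_F,b_F\in\Q$ and $b_F$ is the mean of $F$ on the unit circle. By the same reference, $a_F$ and $b_F$ have the common denominator
\[
q=2^{d+2}\operatorname{lcm}(1,\ldots,d)\operatorname{lcm}(1,\ldots,d/2).
\]
Since $2e^{3/2}<10$, the prime number theorem gives $q=O(10^d)$. If $b_F=0$, a nonzero integral has absolute value at least $1/q$. Otherwise $1\leq q|b_F|\leq q\|F\|_1$, and Theorem \ref{thm: main} gives
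\[
|a_F+b_F\bG|\ \geq\ \frac cq\,\bigl(q|b_F|\bigr)^{1-300000}\ \geq\ c\,\bigl(q\|F\|_1\bigr)^{-300000}.
\]
The corollary follows. \qed

\end{document}
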